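\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Maximal spectral multipliers for contraction semigroups]
{A universal criterion for maximal spectral multipliers of contraction semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ generate a symmetric contraction semigroup on an arbitrary
$\sigma$-finite measure space. We show that a maximal inequality for a family
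of spectral multipliers holds for all such $L$ if and only if it holds for the
Euclidean Laplacian, and if and only if it holds for a dyadic martingale
transform. For holomorphic symbols the angle is optimal and the constants are
dimension-free. We deduce the $\sqrt{\log(1+N)}$ bound for
$\sup_{i\le N}|m_i(L)f|$ without doubling or heat kernel estimates. On $L^2$
it requires only a positivity preserving semigroup and $1/2+\epsilon$
derivatives. We also determine exactly which monotone decay of the dyadic
pieces of $m$ makes $\sup_{t>0}|m(tL)f|$ bounded. The answer is different at
zero and at infinity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Fix $0\le\phi\in C_c^\infty(1/2,2)$ with $\sum_{k\in\Z}\phi(2^{-k}\lambda)=1$
for $\lambda>0$. The Mikhlin--H\"ormander condition makes a Fourier multiplier
$m(D)$ bounded on $L^p(\R^n)$, but it does not control $\sup_{t>0}|m(tD)f|$.
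Suppose that
\[
 \|\phi(|\cdot|)\,m(2^k\cdot)\|_{W^2_s}\le\omega(k),\qquad k\in\Z .
\]
For large $s$, Dappa and Trebels \cite{DT} bounded the maximal function when
$\omega\in\ell^2$. Christ, Grafakos, Honz\'ik and Seeger \cite{CGHS} found
counterexamples with $\omega(k)=\nu(|k|)/\sqrt{\log(|k|+2)}$, for any $\nu$
increasing to infinity. Grafakos, Honz\'ik and Seeger \cite{GHS} then proved
the following, where $\omega^*(1)\ge\omega^*(2)\ge\cdots$ is the nonincreasing
rearrangement of $\omega$.

\begin{proposition}\label{ghs}
Let $1<p<\infty$ and let $s$ be large enough in terms of $n$ and $p$. The
maximal function of $N$ multipliers with $\omega\le1$ has norm
$O(\sqrt{\log(1+N)})$ on $L^p(\R^n)$. The maximal function
$\sup_{t>0}|m(tD)f|$ is bounded on $L^p(\R^n)$ if
\begin{equation}\label{old}
 \omega^*(1)+\sum_{\ell\ge2}\frac{\omega^*(\ell)}{\ell\sqrt{\log\ell}}<\infty .
\end{equation}
\end{proposition}

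Choi \cite{Choi} treated stratified groups. Chen, Lin, Wu and Yan \cite{CLWY}
extended Proposition~\ref{ghs} to self-adjoint operators on doubling spaces.
They assume a Gaussian upper bound, two-sided Gaussian bounds after a Doob
transform, and a Muckenhoupt condition on the harmonic function which defines
the transform. For abstract semigroups there are the maximal theorems of Stein
\cite{St}, Cowling \cite{Co}, Wr\'obel \cite{Wr}, and Deleaval and Kriegler
\cite{DK1,DK2}, all of which need much more than logarithmic decay. Recently,
Kamont, Karagulyan and Lacey \cite{KKL} showed that, for Fourier multipliers
constant on dyadic blocks, the maximal function has the same norm, up to
constants, as its analogue for the Haar system.

\subsection{Spectral multipliers}

Our aim is to show that these maximal inequalities do not depend on the
geometry of the space, and to find the minimal decay.

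Let $(X,\mu)$ be $\sigma$-finite, and let $L$ be nonnegative and self-adjoint
on $L^2(X)$. We say that $L$ generates a \emph{symmetric contraction
semigroup} if $e^{-tL}$ is contractive on $L^p(X)$ for all $1\le p\le\infty$.
We also use a weaker condition, for a single exponent $1<p<\infty$.
\begin{itemize}
\item[(R$_p$)] The semigroup $e^{-tL}$ is strongly continuous on $L^p(X)$, and
each $e^{-tL}$ is dominated by a positive contraction of $L^p(X)$.
\end{itemize}
Symmetric contraction semigroups satisfy (R$_p$) for all $p$ (see \cite{Co}).
Positivity preserving semigroups satisfy (R$_2$).

Multipliers are functions on $(0,\infty)$ and are given the value $0$ at the
origin. Another value would only add a multiple of the projection onto
$\ker L$. For a family $\M$ of bounded continuous multipliers, let
$\|\M\|_{L,p}$ be the least constant such that
\[
 \Big\|\max_{m\in\A}|m(L)f|\Big\|_p\le\|\M\|_{L,p}\|f\|_p
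\]
for all finite $\A\subset\M$ and $f\in L^2\cap L^p$. For
$\M=\{m(t\cdot):t>0\}$ this is the norm of
\[
 M_{m,L}f=\sup_{t>0}|m(tL)f|,
\]
where the supremum is taken in the lattice of measurable functions.

Let $\E_k$ average over the dyadic intervals of length $2^{-k}$ in $\R$, and
put $\D_k=\E_{k+1}-\E_k$. The operator $\mathcal D=\sum_k2^k\D_k$ generates a
symmetric contraction semigroup, since
$e^{-t\mathcal D}=\sum_k(e^{-t2^{k-1}}-e^{-t2^k})\E_k$. Define
\[
 \Gamma(\M)=\sup_{r>0}\|\M\|_{r\mathcal D,2}.
\]
This is the $L^2$ norm of the maximal martingale transform
$\sup_{m\in\M}|\sum_km(r2^k)\D_kf|$, uniformly in $r$. Finally, let
\[
 \delta=\lambda\frac d{d\lambda},\qquad
 \M^{(J)}=\{\delta^jm:m\in\M,\ 0\le j\le J\},\qquad
 \theta_p=\arcsin\Big|1-\frac2p\Big|,
\]
and let $\Sigma_\beta=\{z\ne0:|\arg z|<\beta\}$ for $0<\beta\le\pi$. Our main
result is the following.

\begin{theorem}\label{main}
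Let $1<p<\infty$.
\begin{enumerate}
\item[(i)] Suppose that $L$ satisfies {\rm(R$_p$)} and
\begin{equation}\label{poly}
 \|L^{iu}\|_{p\to p}\le C_0(1+|u|)^\sigma,\qquad u\in\R,
\end{equation}
for some $\sigma\ge0$. If $J>\sigma+1$ is an integer and
$\M\subset C^J(0,\infty)$, then
\[
 \|\M\|_{L,p}\le C_{p,\sigma,J}\,C_0\,\Gamma(\M^{(J)}).
\]
\item[(ii)] Suppose that $L$ generates a symmetric contraction semigroup. If
$\theta_p<\theta<\beta$ and $\M\subset H^\infty(\Sigma_\beta)$, then
\[
 \|\M\|_{L,p}\le C_{p,\theta}\,
 \Gamma\big(\{m(e^{\pm i\theta}\cdot):m\in\M\}\big).
\]
\item[(iii)] Conversely, let $\Delta$ be the Laplacian on $\R^n$, for any
$n\ge1$. If $\M\subset C^1(0,\infty)$, then
\[
 \Gamma(\M)\le C_p\,\|\M^{(1)}\|_{\sqrt{-\Delta},\,p}.
\]
\end{enumerate}
\end{theorem}

The family $\M$ is arbitrary. Since a norm is a supremum of linear
functionals, the theorem also applies to square functions and to variation
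norms of $t\mapsto m(tL)f$. For the dilates of one symbol it gives a necessary
and sufficient condition.

\begin{corollary}\label{equiv}
For $m\in H^\infty(\Sigma_\beta)$ the following are equivalent.
\begin{enumerate}
\item[(a)] There are $n\ge1$ and $1<p<\infty$ such that
$\sup_{|\arg z|\le\alpha}|m(z\sqrt{-\Delta})f|$ is bounded on $L^p(\R^n)$ for
every $\alpha<\beta$.
\item[(b)] The operator $\sup_{|\arg z|\le\alpha}|\sum_km(2^kz)\D_kf|$ is
bounded on $L^2(\R)$ for every $\alpha<\beta$.
\item[(c)] For every symmetric contraction semigroup, every $1<p<\infty$ and
every $\alpha<\beta-\theta_p$, the operator
$\sup_{|\arg z|\le\alpha}|m(zL)f|$ is bounded on $L^p(X)$, with a bound
independent of $X$ and $L$.
\end{enumerate}
Likewise, let $m\in C^\infty(0,\infty)$. If all the operators
$M_{\delta^jm,\sqrt{-\Delta}}$, $j\ge0$, are bounded on one space
$L^q(\R^n)$, $1<q<\infty$, then all the $M_{\delta^jm,L}$ are bounded on
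$L^p(X)$ whenever {\rm(R$_p$)} and \eqref{poly} hold.
\end{corollary}

For $m(z)=e^{-z}$, statement (b) follows from Doob's inequality, and (c) is
the sectorial maximal theorem of Stein and Cowling with the angle of Carbonaro
and Dragi\v cevi\'c \cite{CD}. The angle $\theta_p$ in
Theorem~\ref{main}(ii) cannot be reduced, even for a single multiplier of the
Ornstein--Uhlenbeck operator; see \cite{CD}.

We turn to explicit conditions. They hold in each of two settings, with the
local norm $[m]_k$ indicated.
\begin{itemize}
\item[(A)] $L$ satisfies (R$_p$) and \eqref{poly},
$s>\sigma+1/\min(p,2)$, and $[m]_k=\|\phi\,m(2^k\cdot)\|_{W^2_s(\R)}$.
\item[(B)] $L$ generates a symmetric contraction semigroup, $m$ is holomorphic
on $\Sigma_\beta$ with $\beta>\theta_p$, and
$[m]_k=\sup\{|m(z)|:z\in\Sigma_\beta,\ 2^{k-1}\le|z|\le2^{k+1}\}$.
\end{itemize}
The constants below depend only on $p,s,\sigma,C_0$ in (A), and only on
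$p,\beta$ in (B). When $p=2$, setting (A) contains every positivity preserving
semigroup and every $s>1/2$.

\begin{theorem}\label{finite}
In either setting,
\[
 \Big\|\max_{1\le i\le N}|m_i(L)f|\Big\|_p
 \le C\sqrt{\log(1+N)}\ \sup_{i,k}\,[m_i]_k\ \|f\|_p .
\]
\end{theorem}

To state the result on decay, put
\[
 \|\omega\|_*=\Big(\sum_{\ell\ge1}\frac{\omega^*(\ell)^2}{\ell}\Big)^{1/2},
 \qquad
 \omega_+(k)=\begin{cases}(\log(k+2))^{-1/2},&k\ge0,\\ 0,&k<0.\end{cases}
\]

\begin{theorem}\label{decay}
In either setting, if $[m]_k\le\omega(k)+b\,\omega_+(k)$ for all $k\in\Z$, then
\[
 \|M_{m,L}f\|_p\le C(\|\omega\|_*+b)\|f\|_p .
\]
\end{theorem}

Condition \eqref{old} implies $\omega^*(\ell)=O(1/\sqrt{\log\ell})$, and hence
$\|\omega\|_*<\infty$. For monotone decay, Theorem~\ref{decay} is the best
possible result.

\begin{theorem}\label{sharp}
Let $n\ge1$, $1<p<\infty$ and $s>n/2+1$. Let $\omega\colon\Z\to[0,\infty)$ be
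nondecreasing for $k\le0$ and nonincreasing for $k\ge0$. Then
$M_{m,\sqrt{-\Delta}}$ is bounded on $L^p(\R^n)$ for all $m$ with
$\|\phi\,m(2^k\cdot)\|_{W^2_s}\le\omega(k)$ if and only if
\begin{equation}\label{iff}
 \sup_{k\ge0}\omega(k)\sqrt{\log(k+2)}<\infty
 \qquad\text{and}\qquad
 \sum_{k\ge1}\frac{\omega(-k)^2}{k}<\infty .
\end{equation}
\end{theorem}

For example, let $\omega(k)=(\log|k|)^{-1/2}(\log\log|k|)^{-a}$ for large
$|k|$. Proposition~\ref{ghs} needs $a>1$, and the counterexample of
\cite{CGHS} needs $a<0$. The exact condition is $a\ge0$ as $k\to+\infty$, and
$a>1/2$ as $k\to-\infty$.

The equivalence in Theorem~\ref{main} costs a few derivatives, or an
arbitrarily small angle. We do not characterize boundedness at a fixed finite
smoothness. Nor do we treat operators which have Gaussian bounds but fail
(R$_p$).

The proof of Theorem~\ref{main} combines Meda's Mellin representation
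\cite{Me}, Fendler's dilation \cite{Fe1,Fe2} and Coifman--Weiss transference
\cite{CW}. Xu \cite{Xu} used the last two in a similar way for vector-valued
square functions. There is no Littlewood--Paley theory for
$\ell^\infty$-valued functions, so we arrange that every auxiliary singular
operator acts on the input, which is scalar or Hilbert-valued. The martingale
estimates use the exponential supermartingale behind the inequality of Chang,
Wilson and Wolff \cite{CWW}. The two ends of the spectrum behave differently
in \eqref{iff} because a martingale can adapt its fine scales to its coarse
scales, but not conversely.

Section~\ref{s2} collects the tools, and Section~\ref{s3} proves
Theorem~\ref{main}. Section~\ref{s4} contains the martingale estimates, from
which Theorems~\ref{finite} and~\ref{decay} are deduced in Section~\ref{s5}.
Theorem~\ref{sharp} is proved in Section~\ref{s6}, and examples are given in
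Section~\ref{s7}.

\subsection{Notations}

We write $G_k=\{\xi\in\R:2^k\le|\xi|<2^{k+1}\}$, and $\Delta_k$ is the Fourier
projection onto $G_k$. The Rademacher function $\eps_k$ equals $1$ on the left
half and $-1$ on the right half of each dyadic interval of length $2^{-k}$. A
sequence $(y_k)$ is \emph{predictable} if $y_k=\E_ky_k$. Throughout, $H$ is a
separable Hilbert space and $B=\ell^\infty(\A)$ with $\A$ finite. No constant
depends on $H$ or $\A$. Bounded operators on scalar $L^p$ extend to $L^p(H)$,
by the Marcinkiewicz--Zygmund theorem.

\section{Preliminaries}\label{s2}

\subsection{Martingale transforms}

For a finitely supported sequence $c=(c_k)$ of operators from $H$ to $B$, let
$T_c=\sum_kc_k\D_k$. Let $\gamma_p(c)$ be its norm from $L^p(\R;H)$ to
$L^p(\R;B)$, and put $\gamma=\gamma_2$. By dilation, $\gamma_p$ is invariant
under shifts of $k$. If $V_k$ are contractions of $H$, then
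$\sum_kc_kV_k\D_kf=T_c(\sum_kV_k\D_kf)$, so orthogonality gives
\begin{equation}\label{contr}
 \gamma\big((c_kV_k)_k\big)\le\gamma(c).
\end{equation}
In particular, truncation does not increase $\gamma$. For infinite sequences
or infinite $\A$, we define $\gamma$ as the supremum over finite truncations.

\begin{lemma}\label{extra}
{\rm(i)} For $1<p<\infty$, $C_p^{-1}\gamma(c)\le\gamma_p(c)\le C_p\gamma(c)$.

{\rm(ii)} Suppose that
\[
 \frac1{|I|}\int_I\|T_cf\|_B\le A\Big(\frac1{|I|}\int_I\|f\|_H^2\Big)^{1/2}
\]
whenever $I$ is a dyadic interval and $f$ is supported in $I$ with mean zero.
Then $\gamma(c)\le CA$.
\end{lemma}

\begin{proof}
(i) If $f$ is supported in a dyadic interval and has mean zero, then $T_cf$ is
supported in the same interval. The dyadic Calder\'on--Zygmund decomposition
therefore turns an $L^q$ bound into a weak $(1,1)$ bound. Interpolation gives
$\gamma_p\le C_{p,q}\gamma_q$ for $p<q$. The same argument for the adjoint
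$\sum_kc_k^*\D_k$ covers $p>q$.

(ii) Let $f\in L^4(\R;H)$. On a dyadic interval $I$, the function $T_cf$
differs by a constant from $T_c(\one_I(f-f_I))$, where $f_I$ is the mean of
$f$ on $I$. So the dyadic sharp function of $\|T_cf\|_B$ is at most
$2A(M\|f\|_H^2)^{1/2}$, with $M$ the dyadic maximal operator. The
Fefferman--Stein inequality gives $\gamma_4(c)\le CA$, and we apply (i).
\end{proof}

\subsection{Dyadic blocks}

For $H=\mathbb C$, the next lemma follows from \cite[Theorem 1.1]{KKL} and
Lemma~\ref{extra}. We include the argument of \cite{KKL}.

\begin{lemma}\label{block}
Let $1<p<\infty$. The norm of $\sum_kc_k\Delta_k$ from $L^p(\R;H)$ to
$L^p(\R;B)$ lies between $C_p^{-1}\gamma(c)$ and $C_p\gamma(c)$.
\end{lemma}

\begin{proof}
The Fourier transform of $\D_0g$ is $a(\xi)\widehat h(\xi)$. Here $h$ is the
Haar function of $[0,1)$, and $a$ is $2\pi$-periodic with
$\|a\|_{L^2(0,2\pi)}\le C\|g\|_2$. Since
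$|\widehat h(\xi)|\le C\min(|\xi|,|\xi|^{-1})$, scaling and duality give
$\|\D_{k+j}\Delta_k\|_{2\to2}\le C2^{-|j|/2}$. Hence
$A_j=\sum_k\D_{k+j}\Delta_k$ has norm at most $C2^{-|j|/2}$ on $L^2$. The
$A_j$ are uniformly bounded on each $L^q$, $1<q<\infty$, by the
Littlewood--Paley inequalities for $(\D_k)$ and $(\Delta_k)$ and Stein's
inequality for conditional expectations. By interpolation,
\[
 \sum_j\big(\|A_j\|_{p\to p}+\|A_j^*\|_{p\to p}\big)\le C_p .
\]
The lemma follows from the identities
\[
 \sum_kc_k\Delta_k=\sum_j\Big(\sum_kc_k\D_{k+j}\Big)A_j,\qquad
 \sum_kc_k\D_k=\sum_j\Big(\sum_kc_k\Delta_{k+j}\Big)A_{-j}^*,
\]
since by dilation the norms of the operators in parentheses do not depend
on $j$.
\end{proof}

\subsection{Transference}

Assume (R$_p$). Fendler's theorem \cite{Fe1,Fe2} (see also \cite{Xu}) gives a
space $L^p(Y)$, a strongly continuous group $(U_t)_{t\in\R}$ on it, and maps
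$Q_1\colon L^p(X)\to L^p(Y)$ and $Q_2\colon L^p(Y)\to L^p(X)$, such that
\[
 e^{-tL}=Q_2U_tQ_1,\qquad t\ge0 .
\]
Each of $Q_1,Q_2,U_t$ is dominated by a positive contraction. They therefore
extend contractively to functions with values in any Banach space.

\begin{lemma}[\cite{CW,BGT}]\label{transfer}
Assume {\rm(R$_p$)}. Let $K$ be an integrable function on $(0,\infty)$ whose
values are operators from $H$ to $B$. Let $A$ be the norm of convolution with
$K$ from $L^p(\R;H)$ to $L^p(\R;B)$. Then
\[
 \Big\|\int_0^\infty K(t)e^{-tL}F\,dt\Big\|_{L^p(X;B)}\le A\|F\|_{L^p(X;H)} .
\]
\end{lemma}

\begin{proof}
By approximation in $L^1$ we may suppose that $K$ is supported in $[0,a]$. Put
$G=Q_1F$ and $Z=\int K(t)U_tG\,dt$. For $R>0$ and $y\in Y$ let
$g_y(v)=\one_{[-a,R]}(v)U_{-v}G(y)$. Then $U_{-v}Z(y)=K*g_y(v)$ for
$0\le v\le R$. The $U_v$ are isometries of $L^p(Y;B)$ and of $L^p(Y;H)$, so
\[
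 R\|Z\|^p\le\int_Y\|K*g_y\|_{L^p(\R;B)}^p\,dy\le A^p(R+a)\|G\|^p .
\]
Let $R\to\infty$ and apply $Q_2$.
\end{proof}

We also need the theorem of Carbonaro and Dragi\v cevi\'c \cite{CD} that the
generator of any symmetric contraction semigroup satisfies
\begin{equation}\label{cd}
 \|L^{iu}\|_{p\to p}\le C_p(1+|u|)^{1/2}e^{\theta_p|u|},
 \qquad u\in\R,\quad 1<p<\infty .
\end{equation}

\section{Proof of Theorem~\ref{main}}\label{s3}

Let
\[
 \Psi(z)=\frac z{(1+z)^2}=\int_0^\infty(1-t)e^{-t}e^{-tz}\,dt .
\]

\begin{proposition}\label{synth}
Assume {\rm(R$_p$)}. For $1\le r\le2$ and finitely supported $c$,
\[
 \Big\|\sum_kc_k\Psi(r2^{-k}L)F\Big\|_{L^p(X;B)}
 \le C_p\gamma(c)\|F\|_{L^p(X;H)} .
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{transfer} it suffices to bound the Fourier multiplier
\[
 \sum_kc_k\Psi(ir2^{-k}\xi)
 =\sum_j\Big(\sum_kc_k\one_{G_{k+j}}(\xi)\Big)b_j(\xi),
 \qquad b_j(\xi)=\sum_l\one_{G_{l+j}}(\xi)\Psi(ir2^{-l}\xi).
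\]
We have $|\Psi(i\xi)|+|\xi\Psi'(i\xi)|\le C\min(|\xi|,|\xi|^{-1})$. By the
Marcinkiewicz multiplier theorem, the scalar symbol $b_j$ defines an operator
of norm at most $C_p2^{-|j|}$ on $L^p(\R;H)$. Apply this operator first, then
Lemma~\ref{block}, and sum over $j$.
\end{proof}

Let $\chi$ be a multiple of either $\phi(x)$ or $\exp(-(\log x)^2)$, normalized
by $\int_0^\infty\chi\Psi\,dx/x=1$. For a bounded continuous $m$ put
\begin{equation}\label{mellin}
 \widetilde m(a,u)=\frac1{2\pi}\int_0^\infty m(ax)\chi(x)x^{-iu}\frac{dx}x,
 \qquad a>0,\ u\in\R .
\end{equation}
In every case below, $\sup_a\int|\widetilde m(a,u)|\,du<\infty$. Fourier
inversion then gives
\[
 m(\lambda)\chi(t\lambda)=\int_\R\widetilde m(1/t,u)(t\lambda)^{iu}\,du .
\]
Multiply by $\Psi(t\lambda)$, integrate against $dt/t$, and write $t=r2^{-k}$.
The spectral theorem yields a form of Meda's formula:
\begin{equation}\label{meda}
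 m(L)f=\lim_{K\to\infty}\int_1^2\!\!\int_\R\sum_{|k|\le K}
 \widetilde m(2^k/r,u)\,(r2^{-k})^{iu}\,\Psi(r2^{-k}L)L^{iu}f\,du\,\frac{dr}r .
\end{equation}
The limit is in $L^2$. By Fatou's lemma, $L^p$ bounds which are uniform in $K$
pass to the limit.

Fix a finite $\A\subset\M$ and let
$c_k(r,u)=(\widetilde m(2^k/r,u))_{m\in\A}\in B$. Apply
Proposition~\ref{synth} with $H=\mathbb C$, and remove the factors
$(r2^{-k})^{iu}$ by \eqref{contr}. This gives
\begin{equation}\label{master}
 \Big\|\max_{m\in\A}|m(L)f|\Big\|_p
 \le C_p\int_\R\sup_{1\le r\le2}\gamma(c(r,u))\,\|L^{iu}f\|_p\,du .
\end{equation}

\medskip\noindent\textbf{Proof of (i).}
Take $\chi$ to be a multiple of $\phi$. By \eqref{mellin}, $c(r,u)$ is an
integral over $x$ of the sequences $(m(2^kx/r))_{m,k}$. Each of these has
$\gamma\le\Gamma(\M)$, so $\gamma(c(r,u))\le C\Gamma(\M)$. Integrating by parts
$J$ times in $\log x$ and arguing in the same way, we obtain
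\[
 \gamma(c(r,u))\le C_J(1+|u|)^{-J}\Gamma(\M^{(J)}).
\]
Insert this and \eqref{poly} into \eqref{master}. The integral converges
because $J>\sigma+1$.

\medskip\noindent\textbf{Proof of (ii).}
Take the second choice of $\chi$. Move the integral in \eqref{mellin} to the
ray $\arg x=\alpha$, where $\alpha=-\theta$ if $u\ge0$ and $\alpha=\theta$ if
$u<0$. Then
\begin{equation}\label{rotate}
 \widetilde m(a,u)=\frac{e^{-\theta|u|}}{2\pi}\int_0^\infty
 m(axe^{i\alpha})\chi(xe^{i\alpha})x^{-iu}\frac{dx}x .
\end{equation}
Hence $\gamma(c(r,u))\le Ce^{-\theta|u|}\Gamma(\{m(e^{\pm i\theta}\cdot)\})$.
Since $\theta>\theta_p$, the claim follows from \eqref{cd} and \eqref{master}.

\medskip\noindent\textbf{Proof of (iii).}
Let $A=\|\M^{(1)}\|_{\sqrt{-\Delta},p}<\infty$. First we pass to $n=1$. Test
the maximal inequality on $f(x_1)g(\epsilon x')$, where $\widehat f$ and
$\widehat g$ are smooth with compact support and
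$0\notin\operatorname{supp}\widehat f$. After rescaling $x'$, the symbol
$m(|\xi|)$ becomes $m(|(\xi_1,\epsilon\xi')|)$. Letting $\epsilon\to0$ and
using Fatou's lemma, we get the bound $A$ on $\R$. By dilation, the same bound
holds for the family $\{h(r|\xi|):h\in\M^{(1)}\}$, for each fixed $r>0$.

For $1/2\le t\le1$ let $F_t=\bigcup_k\{\xi\in G_k:t|\xi|\ge2^k\}$. By the
fundamental theorem of calculus,
\[
 \sum_km(r2^k)\one_{G_k}(\xi)
 =m(r|\xi|)-\int_{1/2}^1(\delta m)(rt|\xi|)\,\one_{F_t}(\xi)\,\frac{dt}t .
\]
The functions $\one_{F_t}$, and the indicators of unions of blocks $G_k$, are
uniformly bounded Marcinkiewicz multipliers. We let them act on the input. It
follows that $\max_{m\in\A}|\sum_{|k|\le K}m(r2^k)\Delta_kf|$ has norm at most
$C_pA$ on $L^p(\R)$. Lemma~\ref{block} gives $\Gamma(\M)\le C_pA$. \qed

\begin{proof}[Proof of Corollary~\ref{equiv}]
Let $\M_\alpha=\{m(z\cdot):|\arg z|\le\alpha\}$. If $\alpha+\epsilon<\beta$
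and $|\arg z|\le\alpha$, Cauchy's formula gives
\[
 (\delta m)(z\lambda)=\frac1{2\pi\epsilon}\int_0^{2\pi}
 m\big(z\lambda\exp(\epsilon e^{i\psi})\big)e^{-i\psi}\,d\psi .
\]
Thus $\|\M_\alpha^{(1)}\|_{L,p}\le(1+\epsilon^{-1})\|\M_{\alpha+\epsilon}\|_{L,p}$,
and (a) implies (b) by Theorem~\ref{main}(iii). To get (c) from (b), apply
Theorem~\ref{main}(ii) to $\M_\alpha\subset H^\infty(\Sigma_{\beta-\alpha})$
with $\theta_p<\theta<\beta-\alpha$. Statement (a) is the case $p=2$,
$L=\sqrt{-\Delta}$ of (c). The last assertion follows from parts (iii) and (i)
of the theorem.
\end{proof}

\section{Some estimates for dyadic martingales}\label{s4}

We identify an operator $c_k\colon H\to\ell^\infty(\A)$ with a family of
functionals $(c_{\alpha,k})_{\alpha\in\A}$ on $H$.

\begin{proposition}\label{mart}
{\rm(a)} Let $w(1)\ge w(2)\ge\cdots\ge0$. Suppose that, for each $k$, the
nonincreasing rearrangement of $(\|c_{\alpha,k}\|)_{\alpha\in\A}$ is at most
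$w$. Then $\gamma(c)\le C\|w\|_*$.

{\rm(b)} Suppose that $\A\subset\Z$ and $\|c_{n,k}\|\le\omega_+(k+n)$ for all
$n$ and $k$. Then $\gamma(c)\le C$.
\end{proposition}

\begin{proof}
We verify the condition of Lemma~\ref{extra}(ii). Regard $I$ as a probability
space, with expectation $\E$ and probability $\mathbb P$. Write
$\D_kf=f_k\eps_k$, where $(f_k)$ is predictable. Put $u_k=\|f_k\|_H$ and
$S^2=\sum_ku_k^2$, and normalize $\E S^2=1$. After taking real and imaginary
parts and changing signs, it suffices to bound $\E\max_\alpha(X_\alpha)_+$,
where
\[
 X_\alpha=\sum_kx_{\alpha,k}\eps_k,\qquad
 |x_{\alpha,k}|\le\|c_{\alpha,k}\|\,u_k,
\]
and the $x_{\alpha,k}$ are real and predictable.

Let $Y=\sum_{k\ge k_0}y_k\eps_k$ be a finite sum on $I$ with real predictable
coefficients, where $2^{-k_0}\le|I|$, and let $V=\sum_{k\ge k_0}y_k^2$. Since
$\cosh y\le e^{y^2/2}$, successive conditioning gives
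\begin{equation}\label{super}
 \E_{k_0}\,e^{Y-V/2}\le1 .
\end{equation}

\medskip\noindent\textbf{Proof of (a).}
Let $N_{-1}=1$, and for $j\ge0$ let $N_j=2^{2^j}$ and $w_j=w(N_{j-1})$. By
monotonicity, $\sum_j2^jw_j^2\le C\|w\|_*^2$. So we may normalize
$\sum_j2^jw_j^2=1$, and we ignore those $j$ with $w_j=0$.

For each $k$, rank the indices $\alpha$ by decreasing $\|c_{\alpha,k}\|$, and
let $\A_{j,k}$ consist of those with rank in $[N_{j-1},N_j)$. Put
\[
 X_\alpha^j=\sum_{k:\,\alpha\in\A_{j,k}}x_{\alpha,k}\eps_k,\qquad
 Q_\alpha^j=\sum_{k:\,\alpha\in\A_{j,k}}u_k^2,\qquad
 Z_\alpha^j=w_j^{-2}\big(X_\alpha^j-\tfrac12Q_\alpha^j\big)_+ .
\]
Then $\sum_jQ_\alpha^j\le S^2$ and $\sum_\alpha Q_\alpha^j\le N_jS^2$. The
first of these inequalities gives
\begin{equation}\label{split}
 \max_\alpha X_\alpha\le\tfrac12S^2+\sum_jw_j^2\max_\alpha Z_\alpha^j .
\end{equation}

The function $\Phi(y)=e^y-1-y$ is nonnegative, and increasing for $y\ge0$. By
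\eqref{super} and $\E Y=0$, we have $\E\Phi(Y-V/2)\le\E V/2$. Take
$Y=w_j^{-2}X_\alpha^j$, for which $V\le w_j^{-2}Q_\alpha^j$. Then
$\Phi(Z_\alpha^j)\le\Phi(Y-V/2)$, and therefore
\[
 \E\,\Phi\big(\max_\alpha Z_\alpha^j\big)
 \le\sum_\alpha\frac{\E Q_\alpha^j}{2w_j^2}\le\frac{N_j}{2w_j^2}.
\]
Since $e^y\le2\Phi(y)+4$, Jensen's inequality gives
$\E\max_\alpha Z_\alpha^j\le\log(3N_jw_j^{-2})$. Also
$w_j^2\log w_j^{-2}\le2^jw_j^2+e^{-2^j}$. Hence the right side of
\eqref{split} has expectation at most
\[
 \tfrac12+C\sum_j\big(2^jw_j^2+e^{-2^j}\big)\le C .
\]

\medskip\noindent\textbf{Proof of (b).}
Let $\tau_n$ be the least $\ell\ge0$ such that $u_{\ell-n}>(\ell+1)^{-2}$, with
$\tau_n=\infty$ if there is none. The terms of $X_n$ with $k+n<\tau_n$
contribute at most
\[
 \omega_+(0)\sum_{\ell\ge0}(\ell+1)^{-2}<2 .
\]
On the event $\{\tau_n=\ell\}$ the remaining terms add up to
$Y_{n,\ell}=\sum_{k\ge\ell-n}x_{n,k}\eps_k$. With $\lambda=\log(\ell+2)$, the
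monotonicity of $\omega_+$ gives
$\lambda^2\sum_{k\ge\ell-n}x_{n,k}^2\le\lambda S^2$. Because $(u_k)$ is
predictable, the event $\{\tau_n=\ell\}$ is a union of dyadic intervals of
length $2^{n-\ell}$. So \eqref{super} and Chebyshev's inequality yield
\[
 \E\big[\one_{\{\tau_n=\ell\}}e^{\lambda(Y_{n,\ell}-S^2/2)}\big]
 \le\mathbb P(\tau_n=\ell)\le(\ell+1)^4\,\E u_{\ell-n}^2 .
\]
For each $\ell$ we have $\sum_n\E u_{\ell-n}^2\le1$. Thus, for $y\ge6$,
\[
 \mathbb P\big(\max_nX_n>2+\tfrac12S^2+y\big)
 \le\sum_{\ell\ge0}(\ell+2)^{4-y}\le C2^{-y}.
\]
It follows that $\E\max_n(X_n)_+\le C$.
\end{proof}

We now pass from dyadic to continuous dilations. This costs an arbitrarily
small amount of smoothness.

\begin{lemma}\label{cont}
Let $0<\epsilon\le1$, and let $v\colon(0,\infty)\to H^*$ satisfy
\[
 \|v(2^ka)\|+\frac{\|v(2^ka)-v(2^ka')\|}{|a-a'|^\epsilon}
 \le\omega(k)+b\,\omega_+(k)
\]
for all $k\in\Z$ and distinct $a,a'\in[1,2]$. Then the family
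$c_{t,k}=v(2^kt)$, $t>0$, satisfies $\gamma(c)\le C_\epsilon(\|\omega\|_*+b)$.
\end{lemma}

\begin{proof}
Put $A=\|\omega\|_*+b$. Any sequence with
$\|h_\ell\|\le\omega(\ell)+b\,\omega_+(\ell)$ is the sum of one bounded by
$\omega$ and one bounded by $b\,\omega_+$. By Proposition~\ref{mart}, its
family of shifts $(h_{k+n})_{n,k}$ has $\gamma\le CA$.

Write $t=2^na$ with $1\le a<2$, and let $a_\nu=2^{-\nu}\lfloor2^\nu a\rfloor$.
Then
\[
 v(2^kt)=v(2^{k+n})+\sum_{\nu\ge1}\big(v(2^{k+n}a_\nu)-v(2^{k+n}a_{\nu-1})\big).
\]
The pair $(a_\nu,a_{\nu-1})$ takes $2^\nu$ values. For each value, the $\nu$th
term is a family of shifts with $\gamma\le C2^{-\epsilon\nu}A$. Let
$q=2/\epsilon$. In $L^q$, a maximum over $2^\nu$ values costs a factor
$2^{\nu/q}$. Using Lemma~\ref{extra}(i) twice, we get
\[
 \gamma(c)\le C_q\gamma_q(c)
 \le C_qA\sum_{\nu\ge0}2^{\nu/q-\epsilon\nu}\le C_\epsilon A .\qedhere
\]
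\end{proof}

\section{Proof of Theorem~\ref{finite} and Theorem~\ref{decay}}\label{s5}

To save derivatives we treat the variable $u$ in \eqref{meda} as a Hilbert
space index. Let $H=\ell^2(\Z)$ and $q=\min(p,2)$.

In setting (A), let $\chi$ be a multiple of $\phi$, choose $0<\epsilon<1$ with
$s-\epsilon>\sigma+1/q$, and put $\rho_\nu=(1+|\nu|)^{s-\epsilon}$. In setting
(B), take the second choice of $\chi$, choose
$\theta_p<\theta'<\theta<\beta$, and put $\epsilon=1$ and
$\rho_\nu=e^{\theta'|\nu|}$. For $0\le y<1$ define
\[
 F_y=\big(\rho_\nu^{-1}L^{i(y+\nu)}f\big)_{\nu\in\Z},\qquad
 v_{m,y}(a)=\big(\rho_\nu\,\widetilde m(a,y+\nu)\big)_{\nu\in\Z}.
\]
Use Minkowski's inequality if $p\ge2$, and the inclusion
$\ell^p\subset\ell^2$ if $p<2$. Together with \eqref{poly} or \eqref{cd}, this
gives
\[
 \|F_y\|_{L^p(X;H)}
 \le\Big(\sum_\nu\rho_\nu^{-q}\|L^{i(y+\nu)}f\|_p^q\Big)^{1/q}\le C\|f\|_p .
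\]
Write $u=y+\nu$ in \eqref{meda}, and regard $v_{m,y}(a)$ as a functional on
$H$. For each $k$, the factors $(r2^{-k})^{i(y+\nu)}$ form a diagonal unitary
operator on $H$. So Proposition~\ref{synth} and \eqref{contr} give, for any
finite family $\A$ of multipliers,
\begin{equation}\label{hilb}
 \Big\|\max_{m\in\A}|m(L)f|\Big\|_p
 \le C\sup_{y,r}\gamma\Big(\big(v_{m,y}(2^k/r)\big)_{m\in\A,\,k\in\Z}\Big)\|f\|_p .
\end{equation}

We claim that, uniformly in $y$ and for distinct $a,a'\in[1,2]$,
\begin{equation}\label{holder}
 \|v_{m,y}(2^ka)\|+\frac{\|v_{m,y}(2^ka)-v_{m,y}(2^ka')\|}{|a-a'|^\epsilon}
 \le C\sum_{i\in\Z}2^{-|i|}[m]_{k+i}.
\end{equation}

In setting (A), let $g(x)=m(2^ke^x)\sum_{|i|\le2}\phi(2^{-i}e^x)$. Then
$\|g\|_{W^2_s}\le C\sum_{|i|\le2}[m]_{k+i}$, and
$2\pi\widetilde m(2^ka,\cdot)$ is the Fourier transform of
$g(x+\log a)\chi(e^x)$. For functions $h$ supported in $[-1,1]$, the Sobolev
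norms on the line and on the circle are equivalent, so
\[
 \sum_\nu\rho_\nu^2|\widehat h(y+\nu)|^2\le C\|h\|_{W^2_{s-\epsilon}}^2 .
\]
Multiplication by $\chi(e^x)$ is bounded on $W^2_{s-\epsilon}$, and
$\|g(\cdot+t)-g\|_{W^2_{s-\epsilon}}\le C|t|^\epsilon\|g\|_{W^2_s}$. This
proves \eqref{holder}.

In setting (B), an integration by parts shows that $a\,\partial_a\widetilde m$
is given by \eqref{mellin} with $iu\chi-\delta\chi$ in place of $\chi$.
Rotating the contour as in \eqref{rotate}, we find
\[
 |\widetilde m(2^ka,u)|+\Big|\frac{\partial}{\partial a}\widetilde m(2^ka,u)\Big|
 \le C(1+|u|)e^{-\theta|u|}\sum_i2^{-|i|}[m]_{k+i},\qquad1\le a\le2 .
\]
Since $\theta'<\theta$, \eqref{holder} follows again.

\begin{proof}[Proof of Theorem~\ref{finite}]
By \eqref{holder}, Proposition~\ref{mart}(a) applies to the right side of
\eqref{hilb} with $w=C\sup_{i,k}[m_i]_k\cdot\one_{[1,N]}$. It remains to note
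that $\|\one_{[1,N]}\|_*^2\le1+\log N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{decay}]
Let $\kappa(i)=2^{-|i|}$. The quantity $\|\omega\|_*$ is the supremum, over
injections $\pi\colon\{1,2,\dots\}\to\Z$, of
$(\sum_\ell\omega(\pi(\ell))^2/\ell)^{1/2}$. So it is a translation invariant
norm, and $\|\kappa*\omega\|_*\le3\|\omega\|_*$. Also
$\kappa*\omega_+\le C(\omega_++\kappa)$. The right side of \eqref{holder} is
therefore at most $\omega'(k)+Cb\,\omega_+(k)$, where
$\|\omega'\|_*\le C(\|\omega\|_*+b)$. Since
$v_{m(t\cdot),y}(a)=v_{m,y}(ta)$, the theorem follows from \eqref{hilb} and
Lemma~\ref{cont}.
\end{proof}

\section{Proof of Theorem~\ref{sharp}}\label{s6}

The operator $\sqrt{-\Delta}$ satisfies (R$_p$), and it satisfies \eqref{poly}
with $\sigma=n/2$. So \eqref{iff} is sufficient, by Theorem~\ref{decay}.

For a scalar sequence $a$, let $\gamma^\sharp(a)$ be the value of $\gamma$ on
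the family of shifts $(a_{k+n})_{n,k}$. In this section $n$ denotes a shift.
Suppose that \eqref{iff} fails. We shall prove that
\begin{equation}\label{unb}
 \sup\{\gamma^\sharp(a):|a_k|\le\omega(k)\text{ for all }k\}=\infty .
\end{equation}
This suffices. Indeed, $\gamma^\sharp$ is a supremum of continuous seminorms on
the Banach space of sequences with $|a_k|\le C\omega(k)$. By the uniform
boundedness principle, there is then a single $a$ with $|a_k|\le\omega(k)$ and
$\gamma^\sharp(a)=\infty$. Let $m(\lambda)=\sum_ka_k\eta(2^{-k}\lambda)$, where
$\eta$ is smooth, $\eta(1)=1$, and $\eta$ is supported close enough to $1$ that
$\phi(\lambda)m(2^k\lambda)=a_k\phi(\lambda)\eta(\lambda)$. Both $m$ and
$\delta m$ have local norms at most $C_s\omega(k)$. Since $m(2^k)=a_k$, the
dilates of $m$ have $\Gamma=\infty$. By Theorem~\ref{main}(iii), one of
$M_{m,\sqrt{-\Delta}}$ and $M_{\delta m,\sqrt{-\Delta}}$ is unbounded.

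To prove \eqref{unb}, let $e_\nu(d)$ be $1$ or $-1$ according as the $\nu$th
binary digit of the integer $d\ge0$ is $0$ or $1$.

\medskip\noindent\textbf{Case 1. The first condition in \eqref{iff} fails.}
This is the martingale form of the example in \cite{CGHS}. For $K\ge1$ put
\[
 a_{\nu2^K+d}=\omega(K2^K)\,e_\nu(d),\qquad0\le\nu<K,\quad0\le d<2^K,
\]
and let $a$ vanish elsewhere. Let $f=\sum_{\nu<K}\eps_{\nu2^K}$ on $[0,1)$. At
each point, choose $0\le n<2^K$ with $e_\nu(n)=\eps_{\nu2^K}$ for all $\nu<K$.
Then $\sum_ka_{k+n}\D_kf=K\omega(K2^K)$, while $\|f\|_2=\sqrt K$. So
$\gamma^\sharp(a)\ge\sqrt K\,\omega(K2^K)$, which is unbounded in $K$ by the
monotonicity of $\omega$.

\medskip\noindent\textbf{Case 2. The second condition in \eqref{iff} fails.}
Now the martingale selects the shift in stages, and each stage is placed
according to the outcome of the earlier ones. For $j\ge1$ define
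\[
 K_j=2^j,\qquad P_1=1,\qquad P_{j+1}=2^{K_j}P_j,\qquad
 R_j=2K_jP_{j+1},\qquad w_j=\omega(-R_j).
\]
We have $2R_{j-1}\le R_j\le2^{2^{j+2}}$, so the intervals $[-R_j,-R_j/2)$ are
disjoint. Each integer in the $j$th interval has a unique representation
\[
 \ell=-R_j+\nu P_{j+1}+dP_j+h,\qquad
 0\le\nu<K_j,\quad0\le d<2^{K_j},\quad0\le h<P_j .
\]
Put $a_\ell=w_je_\nu(d)$, and let $a$ vanish outside these intervals. Then
$|a_\ell|\le\omega(\ell)$.

Fix $J$ and a dyadic interval $I$ of length $2^{R_J}$. At each point of $I$ we
define digits $d_J,\dots,d_1$, in this order. At stage $j$, put
$n_j=\sum_{j<i\le J}d_iP_i$ and use the levels
\[
 k_{j,\nu}=-R_j+\nu P_{j+1}-n_j,\qquad0\le\nu<K_j .
\]
Define $0\le d_j<2^{K_j}$ by $e_\nu(d_j)=\eps_{k_{j,\nu}}$ for all $\nu<K_j$.
The levels increase within each stage. They also increase from one stage to
the next, since $d_jP_j<P_{j+1}$ gives
\[
 k_{j-1,0}=-R_{j-1}-d_jP_j-n_j>-\tfrac12R_j-P_{j+1}-n_j=k_{j,K_j-1}.
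\]
Hence the event that level $k$ is used at stage $j$ depends only on the
$\eps_i$ with $i<k$. Put
\[
 f=\one_I\sum_{j=1}^J\sum_{\nu<K_j}w_j\eps_{k_{j,\nu}},
 \qquad W=\sum_{j=1}^JK_jw_j^2 .
\]
It follows that $\D_kf=w_j\eps_k$ where level $k$ is used at stage $j$, and
that $\D_kf=0$ elsewhere. Thus $\|f\|_2^2=W|I|$.

At each point of $I$ take $n=\sum_{j\le J}d_jP_j$. Then
\[
 k_{j,\nu}+n=-R_j+\nu P_{j+1}+d_jP_j+\sum_{i<j}d_iP_i ,
\]
and the last sum is less than $P_j$. Therefore
$a_{k_{j,\nu}+n}=w_j\eps_{k_{j,\nu}}$, and $\sum_ka_{k+n}\D_kf=W$. We conclude
that
\[
 \gamma^\sharp(a)^2\ge W\ge\sum_{j=1}^J2^j\,\omega\big(-2^{2^{j+2}}\big)^2 .
\]
By monotonicity, the $j$th term is at least a constant times the sum of
$\omega(-k)^2/k$ over $2^{2^{j+2}}\le k<2^{2^{j+3}}$. Letting $J\to\infty$
proves \eqref{unb}. \qed

\section{Applications}\label{s7}

\subsection{Positivity preserving semigroups}

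On $L^2$, \eqref{poly} holds with $\sigma=0$ and $C_0=1$. So
Theorems~\ref{finite} and~\ref{decay} hold on $L^2$ for every $s>1/2$, with
constants depending only on $s$, whenever $e^{-tL}$ preserves positivity. This
includes all operators satisfying the hypothesis (H-2) of \cite{CLWY}, where
more than $n/2$ derivatives are required. It also includes
$-\Delta+a|x|^{-2}$ on $\R^n$, $n\ge3$, for every $a\ge-(n-2)^2/4$, although
the Gaussian upper bound fails for $a<0$. The exponent $1/2$ cannot be lowered,
since $W^2_{1/2}(\R)$ contains unbounded functions.

\subsection{Schr\"odinger and Bessel operators}

Suppose that a symmetric contraction semigroup has Gaussian upper bounds on a
space of doubling dimension $n$. By \cite[Theorem 3.1]{DOS} and interpolation,
\eqref{poly} holds for every $\sigma>n|1/p-1/2|$. So Theorems~\ref{finite}
and~\ref{decay} hold on $L^p$ for all $1<p<\infty$, provided that
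\[
 s>n\Big|\frac1p-\frac12\Big|+\frac1{\min(p,2)} .
\]
This covers the four classes of examples in \cite[Section 7]{CLWY}, although
for $p$ far from $2$ the smoothness required there can be lower than ours. It
also covers $-\Delta+V$ on $\R^n$ for every
$0\le V\in L^1_{\rm loc}$. No harmonic function, lower heat kernel bound or
weight condition is needed.

\subsection{Spaces without doubling}

Corollary~\ref{equiv} and setting (B) apply to the Laplace--Beltrami operator
of every complete Riemannian manifold. They also apply to every reversible
Markov chain in continuous time, and to the Ornstein--Uhlenbeck operator in
finite or infinite dimension. For instance, in all these cases, if
$\beta>\theta_p$ then
\[
 \Big\|\max_{1\le i\le N}|m_i(L)f|\Big\|_p
 \le C_{p,\beta}\sqrt{\log(1+N)}\,
 \max_i\|m_i\|_{H^\infty(\Sigma_\beta)}\,\|f\|_p .
\]

\end{document}
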